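\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\def\R{\mathbb{R}}
\def\hat{\widehat}

\title{Semiparametric PCA without separation:\\ identifiability and optimal estimation of elliptical mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The principal components of an elliptical distribution can be recovered under a fixed proportion of contamination if the outliers avoid a central region. We show that no such region is needed when the contamination is a finite mixture of elliptical distributions. The reason is a general theorem: in every dimension $p\ge2$, finite mixtures of elliptical distributions are identifiable, even when each component has its own unknown radial law. The components may overlap to any degree and need not have densities or moments. We also prove a dimension-free quantitative version. It shows that all centers and shape matrices can be estimated at the minimax rate $\sqrt{p/n}+\varepsilon$ when a further fraction $\varepsilon$ of the data is arbitrary. For a fixed number of components, a polynomial-time algorithm attains the rate $n^{-1/2}+\varepsilon$ up to a polynomial factor in $p$.
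\end{abstract}

\section{Introduction}

This article studies principal component analysis (PCA) for data from
\begin{equation}\label{huber}
(1-\pi)F+\pi H .
\end{equation}
Here $F$ is an elliptical distribution on $\R^p$ with center $\mu_0$, scatter matrix $V_0$ and an unknown radial law, and $H$ is a contamination. The targets are the eigenvectors of $V_0$. When $\pi=0$, the estimator of Tyler (1987) is root-$n$ consistent whatever the radial law. When $H$ is arbitrary, the minimax error is of order $\sqrt{p/n}+\pi$ (Chen, Gao and Ren, 2018). Under further conditions, Novikov (2025) comes within a logarithmic factor of the second term in polynomial time. That term is a bias, and more data do not reduce it.

Hung, Huang and Eguchi (2022) proposed a semiparametric PCA designed to remove this bias. Its estimating equations stay unbiased if $H$ gives no mass to some ellipsoid around $\mu_0$. In their simulations, however, $F$ and $H$ are two multivariate $t$-distributions, so no such ellipsoid exists. Their procedure loses accuracy when the two overlap heavily, and they leave that case open. Behind it lies a basic question: if elliptical populations with unknown radial laws are superimposed, does the resulting distribution determine them? The model is
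\begin{equation}\label{mix}
P=\sum_{j=1}^k w_jF_j,
\end{equation}
where each $F_j$ is elliptical with its own center, shape and radial law.

Earlier results on (\ref{mix}) restrict the radial laws. Gaussian mixtures are identifiable (Yakowitz and Spragins, 1968). Holzmann, Munk and Gneiting (2006) extended this to generators that are known or belong to suitable parametric families. For translates of one unknown symmetric distribution on the line, identifiability holds for two or three components apart from exceptional configurations (Bordes, Mottelet and Vandekerkhove, 2006; Hunter, Wang and Hettmansperger, 2007). Butucea and Vandekerkhove (2014) obtained root-$n$ rates for two components. Other nonparametric results assume independent coordinates (Hall and Zhou, 2003) or well-separated components (Aragam et al., 2020).

Polynomial-time estimation of overlapping mixtures has a similar scope. It is known for Gaussian components (Kalai, Moitra and Valiant, 2010; Moitra and Valiant, 2010; Belkin and Sinha, 2010), also with outliers (Bakshi et al., 2022). Kalavasis et al.\ (2026) treat translates of certain given, possibly heavy-tailed, distributions. To our knowledge, even the identifiability of (\ref{mix}) with unrestricted radial laws had not been established.

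We settle identifiability, determine the rate of estimation and give a polynomial-time algorithm.
\begin{itemize}
\item[(a)] Model (\ref{mix}) is identifiable for every $k$ and every $p\ge2$. This includes $k$, the weights and the radial laws.
\item[(b)] A minimum distance estimator recovers all centers and shapes at the minimax rate $\sqrt{p/n}+\varepsilon$, where $\varepsilon$ is an additional fraction of arbitrary outliers. This is also the rate for a single Gaussian distribution.
\item[(c)] For fixed $k$, the rate $n^{-1/2}+\varepsilon$ is attained in polynomial time, up to a polynomial factor in $p$.
\item[(d)] In model (\ref{huber}), PCA is therefore root-$n$ consistent for every fixed $\pi<1/2$ and every finite elliptical mixture $H$, however much $H$ overlaps $F$.
\end{itemize}

Section 2 develops the theory and the algorithm. Section 3 treats tuning and PCA, and Section 4 discusses limitations. The proofs are in the Appendix.

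\section{Methodology}

\subsection{Semiparametric identification}

A scatter matrix is determined only up to scale, so we normalize it by $V_{11}=1$. For $\theta=(\mu,V)$ with $V$ positive definite, write
\[
d(x,\theta)=(x-\mu)^\top V^{-1}(x-\mu),\qquad
|\theta-\theta'|=\max\{\|\mu-\mu'\|,\|V-V'\|\},
\]
using the Euclidean and operator norms. A finite signed measure is \emph{$\theta$-elliptical} if it is invariant under the affine maps that preserve $d(\cdot,\theta)$. Equivalently, its Fourier transform is $e^{it^\top\mu}$ times a function of $t^\top Vt$. The $\theta$-elliptical distributions are the laws of $\mu+RV^{1/2}U$, where $U$ is uniform on the unit sphere and $R\ge0$ is independent of $U$.

In (\ref{mix}) we assume that $w_j>0$, that $F_j$ is $\theta_j$-elliptical with no atom at $\mu_j$, and that the $\theta_j$ are distinct. The last two conditions remove trivial ambiguities. A point mass is elliptical for every shape, and components with the same $\theta$ merge into one.

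\begin{theorem}[identifiability]\label{thm.id}
Let $p\ge2$ and let $\theta_0,\dots,\theta_K$ be distinct. Let $\nu_j$ be a $\theta_j$-elliptical finite signed measure with $\nu_j(\{\mu_j\})=0$. If $\sum_j\nu_j=0$, then every $\nu_j$ is zero. Consequently, in model (\ref{mix}), $P$ determines $k$ and, up to order, the triples $(w_j,\theta_j,F_j)$.
\end{theorem}

The theorem fails for $p=1$, since the uniform law on $[0,2]$ is the average of those on $[0,1]$ and $[1,2]$. It also fails for continuous mixtures, since $N(0,2I)$ is a mixture of translates of $N(0,I)$.

The idea of the proof is as follows. By projection, it suffices to work in the plane. There an elliptical measure is annihilated by the generator of rotations along its ellipses, whatever its radial law. The generators for different $\theta_j$ do not commute, but a suitable product $D$ of shifted generators annihilates $\nu_1,\dots,\nu_K$ simultaneously. Hence $D\nu_0=0$. Now expand $D\nu_0$ in a Fourier series in the angle around $\mu_0$. The term of highest frequency involves just one derivative of the radial function of $\nu_0$. That function is therefore a polynomial, and finite mass forces it to vanish.

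Eliminating unknown functions by repeated differentiation is Abel's method for functional equations (see Pereira and Pirio, 2015). The bookkeeping of frequencies is the usual weight argument for Lie algebras.

\begin{remark}
The construction also gives estimating equations that are free of all radial laws. If $D$ annihilates every component, then $E_P(D^{t}f)=0$ for each test function $f$, where $D^t$ is the transpose of $D$. Take $k=1$, $p=2$ and a standardized complex coordinate $z$. The choices $f=z\,w(|z|^2)$ and $f=z^2w(|z|^2)$ then give the equations of Hung, Huang and Eguchi (2022).
\end{remark}

\subsection{Stability}

Rates require a quantitative form of the assumptions in (\ref{mix}). For $\Delta\ge2$, let
\[
\Theta_\Delta=\{\theta:\ \|\mu\|\le\Delta,\ \Delta^{-1}I\preceq V\preceq\Delta I\}.
\]
For $X\sim F_j$, let $\rho_j$ be the length of the first two coordinates of $V_j^{-1/2}(X-\mu_j)$. Put
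\[
t_j(T)=\Pr\{\rho_j^2\notin[1/T,T]\},\qquad t(T)=\max_jt_j(T).
\]
Then $t(T)\to0$ as $T\to\infty$. For Gaussian or $t$ components, these functions do not depend on $p$.

\begin{definition}[parameter class]
The class $\mathcal M_p(k,\Delta)$ consists of the mixtures (\ref{mix}) such that, for all $j\ne l$,
\[
\theta_j\in\Theta_\Delta,\qquad |\theta_j-\theta_l|\ge1/\Delta,\qquad w_j\{1-t_j(\Delta)\}\ge1/\Delta .
\]
\end{definition}

Every mixture (\ref{mix}) lies in this class for some $\Delta$. The last condition only asks each component to put some mass at a moderate scale. Throughout, $C$ denotes a constant that depends only on $k$ (or $K$) and may change between occurrences. Constant factors are absorbed into powers of $\Delta$.

We compare distributions through bivariate distribution functions. For a signed measure $\nu$ on $\R^2$, define
\[
\|\nu\|_*=E\,\big|\nu\{x:x_1\le S_1,\ x_2\le S_2\}\big|,
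\]
where $S_1,S_2$ are independent standard Cauchy variables. For $v\perp e_1$, let $B_vx=(x_1,v^\top x)$, and write $B_v\nu$ for the image of $\nu$. For $p\ge3$, let $\|\nu\|_*$ be the supremum of $\|B_v\nu\|_*$ over unit vectors $v\perp e_1$.

\begin{theorem}[dimension-free stability]\label{thm.stab}
Let $P\in\mathcal M_p(k,\Delta)$. Let $Q=\sum_{j=1}^kw_j'F_j'$ be any mixture of elliptical distributions, with unrestricted parameters $\theta_j'$ and weights $w_j'\ge0$. If $\delta=\|P-Q\|_*\le\Delta^{-C}$, then after relabeling,
\begin{align}
\max_j|\theta_j'-\theta_j|&\le\Delta^C\delta,\label{par}\\
\max_j|w_j'-w_j|&\le t(T)+(\Delta T)^C\delta^{1/C}\quad\text{for every }T\ge2.\label{wt}
\end{align}
Moreover, no mixture with fewer than $k$ components is within $\Delta^{-C}$ of $P$.
\end{theorem}

The bound (\ref{par}) is linear in $\delta$, although the model contains $k$ unknown functions. This is what produces parametric rates.

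\subsection{Rate of estimation}

Let $n$ observations be drawn independently from $P$, and let an adversary replace at most $\varepsilon n$ of them. Write $\hat P$ for the resulting empirical distribution. Let $\hat Q$ minimize $\|\hat P-Q\|_*$, up to $n^{-1/2}$, over all mixtures of $k$ elliptical distributions. Denote its parameters by $\hat\theta_j=(\hat\mu_j,\hat V_j)$ and its weights by $\hat w_j$. This is a minimum distance estimator in the sense of Donoho and Liu (1988). It uses neither $\Delta$ nor $\varepsilon$.

\begin{theorem}[minimax rate]\label{thm.rate}
Let $P\in\mathcal M_p(k,\Delta)$ and $0<\alpha<1$. Suppose that
\[
\delta_n=\varepsilon+\sqrt{\frac{p+\log(1/\alpha)}n}\le\Delta^{-C}.
\]
With probability at least $1-\alpha$, after relabeling,
\[
\max_j|\hat\theta_j-\theta_j|\le\Delta^C\delta_n,
\]
and the weights $\hat w_j$ satisfy (\ref{wt}) with $\delta=\delta_n$.
\end{theorem}

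For fixed $k$ and large fixed $\Delta$, the order $\sqrt{p/n}+\varepsilon$ cannot be improved. Indeed, take one component to be Gaussian and the others to be known. A sample from the mixture can then be simulated from a sample of the Gaussian component, so the lower bounds of Chen, Gao and Ren (2018) apply.

\subsection{Implementation}

In the plane, the minimization can be carried out by a grid search. Let $\sigma(\theta,R)$ be the law of $\mu+RV^{1/2}U$ on $\R^2$ for a fixed radius $R$. Consider the planar parameters in $\Theta_{8\Delta}$ whose entries are multiples of $1/n$. For each $k$-tuple of them, consider the mixtures of the measures $\sigma(\theta_j,R)$ with $R\in\{1/n,2/n,\dots,n\}$. Finding the best weights for a given tuple is a linear program, up to an error $O(1/n)$. We call the best mixture over all tuples the \emph{planar fit}.

We pass from the plane to $\R^p$ by matching nearby projections, a device due to Kalai, Moitra and Valiant (2010).

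\medskip\hrule\smallskip
\noindent{\bf Algorithm 1.} Estimation of an elliptical mixture, given $k$ and $\Delta$
\smallskip\hrule
\begin{enumerate}
\item Draw $v$ uniformly from the unit sphere of $e_1^\perp$. Set $h=c/(p\Delta^2)$, where $c>0$ is a small constant depending on $k$.
\item Compute the planar fit to $B_u\hat P$ for each
\[
u\in\{v,\ v+he_i,\ v+he_i+he_l:\ 2\le i\le l\le p\}.
\]
\item Give each fitted parameter the label of the nearest parameter fitted at $u=v$. This yields estimates of $\mu_{j1}$, $u^\top\mu_j$, $e_1^\top V_ju$ and $q_j(u)=u^\top V_ju$.
\item Recover $\mu_j$ and the first row of $V_j$ by first differences in $u$. Recover the other entries from
\[
2h^2(V_j)_{il}=q_j(v+he_i+he_l)-q_j(v+he_i)-q_j(v+he_l)+q_j(v).
\]
Output these estimates and the weights fitted at $u=v$.
\end{enumerate}
\hrule\medskip

\begin{theorem}[polynomial time]\label{thm.alg}
Algorithm 1 uses $(np\Delta)^C$ arithmetic operations. Suppose that $P\in\mathcal M_p(k,\Delta)$ and $\delta=\varepsilon+n^{-1/2}\le(p\Delta)^{-C}$. With probability at least $0.9$, its output satisfies (\ref{par}) and (\ref{wt}) with $\Delta$ replaced by $p\Delta$.
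\end{theorem}

\section{Self-Tuning and Principal Components}

The only input of the estimator in Theorem \ref{thm.rate} is $k$, and it can be read from the data. Let $\hat k$ be the smallest number of components for which $\inf_Q\|\hat P-Q\|_*\le(p/n)^{1/4}$.

\begin{corollary}[number of components]\label{cor.k}
In the setting of Theorem \ref{thm.rate}, suppose that $C\delta_n\le(p/n)^{1/4}\le\Delta^{-C}$. Then $\hat k=k$ with probability at least $1-\alpha$.
\end{corollary}

We now return to (\ref{huber}). Let $\lambda_1\ge\dots\ge\lambda_p$ be the eigenvalues of $V_0$, and let $\Pi_m$ be the projection onto its $m$ leading eigenvectors. Let $\hat\Pi_m$ be the corresponding projection for the fitted component of largest weight.

\begin{corollary}[PCA under overlapping contamination]\label{cor.pca}
Suppose that $P=(1-\pi)F+\pi H\in\mathcal M_p(k,\Delta)$, where $F$ is the component of weight $1-\pi>1/2$. Suppose also that $\lambda_m>\lambda_{m+1}$. Choose $T\ge2$ with $t(T)\le(1-2\pi)/4$. If $\delta_n\le\{(1-2\pi)/(\Delta T)\}^C$, then with probability at least $1-\alpha$,
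\[
\|\hat\Pi_m-\Pi_m\|\le\frac{\Delta^C\delta_n}{\lambda_m-\lambda_{m+1}} .
\]
\end{corollary}

The bound has no bias term in $\pi$. Only the unstructured fraction $\varepsilon$ causes bias. The corollary covers the simulation model of Hung, Huang and Eguchi (2022) at every distance between the two centers, including zero. Algorithm 1 gives the same conclusion with probability $0.9$, with $p\Delta$ in place of $\Delta$ and $\varepsilon+n^{-1/2}$ in place of $\delta_n$.

\section{Discussions}

Elliptical symmetry alone is enough to tell overlapping populations apart. For a fixed number of components, ignorance of the radial laws does not change the rate for the centers and shapes.

The results have three limitations. First, the exponents in our proofs grow at least exponentially with $k$, and Algorithm 1 is not meant for practical use. Some growth with $k$ is unavoidable even for Gaussian mixtures (Moitra and Valiant, 2010). Second, the estimator with the optimal dependence on $p$ is not known to be efficiently computable. Algorithm 1 loses a power of $p$, also in the term $\varepsilon$. Third, our bounds depend on the condition numbers through $\Delta$. For Gaussian mixtures, Bakshi et al.\ (2022) obtain guarantees in total variation whose contamination term depends on neither the dimension nor the condition numbers. We do not know whether this is possible for unknown radial laws.

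\appendix
\section{Proofs}

If $\nu$ is $\theta$-elliptical and $0\ne v\perp e_1$, then $B_v\nu$ is elliptical with parameter $\theta(v)=(B_v\mu,B_vVB_v^\top)$. If $X\sim F_j$, then $d(B_vX,\theta_j(v))$ has the law of $\rho_j^2$. When $p=2$, the unit vector $v$ in Sections A.2--A.3 is taken to be $e_2$.

For a smooth $f$ supported in $[-M,M]^2$, Fubini's theorem gives
$\int f\,d\nu=\int\partial_1\partial_2f(s)\,\nu\{x\le s\}\,ds$. Hence
\begin{equation}\label{dual}
\Big|\int f\,d\nu\Big|\le10(1+M^2)^2\|f\|_{C^2}\|\nu\|_* .
\end{equation}

\subsection{Isolating one component in the plane}

\begin{proposition}\label{prop}
Let $K\ge1$, $\Delta,T\ge2$ and $0<\eta<1$. For $0\le j\le K$, let $\nu_j$ be a $\theta_j$-elliptical finite signed measure on $\R^2$, and put $\nu=\sum_j\nu_j$. Suppose that $\theta_0\in\Theta_\Delta$, that $\nu_0$ has total variation at most $2$, and that
\[
\gamma=\min\{1,|\theta_1-\theta_0|\}>0,\qquad|\theta_j-\theta_0|\ge1/\Delta\quad(j\ge2).
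\]
Then every smooth $\chi$ supported in $[1/T,T]$ with $\|\chi\|_{C^2}\le1$ satisfies
\[
\Big|\int\chi(d(x,\theta_0))\,d\nu_0\Big|\le\eta+\gamma^{-1}(\Delta T/\eta)^C\|\nu\|_* .
\]
\end{proposition}

\begin{proof}
Put $A=\Delta T/\eta$. Identify $V_0^{-1/2}(x-\mu_0)$ with a complex number $z$, so that $d(x,\theta_0)=|z|^2$. We regard measures as distributions in $z$.

\emph{Step 1: rotation generators.}
In this coordinate, $d(\cdot,\theta_j)$ is a positive multiple of $|\zeta|^2$, where
\[
\zeta=(z-m)+\kappa\overline{(z-m)}
\]
for some $m\in\mathbb C$ and $|\kappa|<1$. The measure $\nu_j$ is invariant under $\zeta\mapsto e^{it}\zeta$. It is therefore annihilated by $\Omega_j=\zeta\partial_\zeta-\bar\zeta\partial_{\bar\zeta}$. In particular, $\Omega_0=z\partial_z-\bar z\partial_{\bar z}$. Changing variables gives
\begin{equation}\label{gen}
\Omega_j=-\bar b\,z\partial_{\bar z}-\bar c\,\partial_{\bar z}+a\,\Omega_0+c\,\partial_z+b\,\bar z\partial_z,
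\end{equation}
where
\[
b=\frac{2\kappa}{1-|\kappa|^2},\qquad a=\sqrt{1+|b|^2},\qquad c=-am-b\bar m .
\]
Let $g=\max\{|b|,|c|\}$. If $g\le1/2$, then $|\kappa|\le g/2$ and $|m|\le|c|/(a-|b|)\le2g$. In the original coordinates this gives $|\theta_j-\theta_0|\le\Delta^Cg$.

Let $a_j,b_j,c_j$ be $a,b,c$ divided by $N_j=1+g$. These numbers have modulus at most one, and
\begin{equation}\label{gj}
g_j:=\max\{|b_j|,|c_j|\}=\frac g{1+g}\ge\Delta^{-C}\min\{1,|\theta_j-\theta_0|\}.
\end{equation}

\emph{Step 2: a common annihilator.}
The five vector fields in (\ref{gen}) span the space $\mathfrak g$ of complex affine vector fields with zero divergence. For each $j$, another basis of $\mathfrak g$ is
\[
\zeta\partial_{\bar\zeta},\quad\partial_{\bar\zeta},\quad\Omega_j,\quad\partial_\zeta,\quad\bar\zeta\partial_\zeta .
\]
These are eigenvectors of $[\Omega_j,\cdot\,]$ with eigenvalues $2,1,0,-1,-2$. Suppose that $W$ is a product of at most $s$ of them. Then $\Omega_jW\nu_j=\ell\,W\nu_j$ for an integer $\ell$ with $|\ell|\le2s$. Define $D_0=1$, $r_0=0$, and
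\[
D_j=\Big\{\prod_{|\ell|\le2r_{j-1}}\frac{\Omega_j-\ell}{N_j}\Big\}D_{j-1},\qquad r_j=5r_{j-1}+1 .
\]
The operator $D_{j-1}$ is a linear combination of products of at most $r_{j-1}$ elements of $\mathfrak g$. Hence $D_j\nu_j=0$. With $D=D_K$ and $r=r_K$, we obtain
\begin{equation}\label{kill}
D\nu_0=D\nu .
\end{equation}
Write $D=Z_r\cdots Z_1$, where $Z_s=(\Omega_j-\ell)/N_j$ for some $j=j(s)$ and $\ell=\ell(s)$. The first factor is $Z_1=\Omega_1/N_1$. All other factors have $j(s)\ge2$.

\emph{Step 3: test functions.}
We approximate $\chi$ by the $r$th derivative of a compactly supported function. Let
\[
\phi_0(u)=\int_0^u\frac{(u-y)^{r-1}}{(r-1)!}\chi(y)\,dy,\qquad\phi(u)=\phi_0(u)\,\omega(u/M).
\]
Here $M\ge T$, and $\omega$ is a fixed smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We have $\phi^{(r)}=\chi$ outside $[M,2M]$. On that interval $\chi=0$ and $|\phi_0^{(i)}(u)|\le Tu^{r-1-i}$ for $i<r$, so $|\phi^{(r)}|\le CT/M$. Taking $M$ to be a large constant multiple of $T/\eta$ gives
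\begin{equation}\label{approx}
\sup|\phi^{(r)}-\chi|\le\eta/4 .
\end{equation}
For $0\le e\le r$, let $f_e(z)=z^{-r-e}\phi(|z|^2)$. These functions are smooth, are supported in $1/T\le|z|^2\le2M$, and satisfy $\|f_e\|_{C^{r+2}}\le A^C$. Since $\partial_{\bar z}^r\phi(|z|^2)=z^r\phi^{(r)}(|z|^2)$,
\begin{equation}\label{top}
\langle z^e\partial_{\bar z}^r\nu_0,f_e\rangle=(-1)^r\int\phi^{(r)}(|z|^2)\,d\nu_0 .
\end{equation}

\emph{Step 4: complex rotations.}
For $\lambda\in\mathbb C\setminus\{0\}$, define
\[
Z_s(\lambda)=-\lambda^2\bar b_j\,z\partial_{\bar z}-\lambda\bar c_j\,\partial_{\bar z}+a_j\Omega_0-\ell/N_j+\lambda^{-1}c_j\,\partial_z+\lambda^{-2}b_j\,\bar z\partial_z
\]
and
\[
\Phi_e(\lambda)=\langle Z_r(\lambda)\cdots Z_1(\lambda)\nu_0,f_e\rangle .
\]
When $|\lambda|=1$, we have $Z_s(\lambda)=\mathcal R_\lambda Z_s\mathcal R_\lambda^{-1}$, where $(\mathcal R_\lambda f)(z)=f(\lambda z)$. Since $\nu_0$ is rotation invariant, (\ref{kill}) gives
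\[
\Phi_e(\lambda)=\langle\nu,D^t\mathcal R_\lambda^{-1}f_e\rangle\qquad(|\lambda|=1).
\]
In the original coordinates, the test function on the right has $C^2$ norm at most $A^C$ and is supported in $[-A^C,A^C]^2$. By (\ref{dual}), $|\Phi_e|\le A^C\|\nu\|_*$ on the unit circle. Now $\lambda^{-2r}\Phi_e(\lambda)$ is a polynomial in $1/\lambda$, so the maximum principle yields
\begin{equation}\label{upper}
|\Phi_e(L)|\le L^{2r}A^C\|\nu\|_*\qquad(L\ge1).
\end{equation}

\emph{Step 5: the dominant term.}
Let $0<\tau<1/2$. By (\ref{gj}), we can take $L_0=\Delta^C/\tau$ such that $L_0g_j\ge1/\tau$ for all $j\ge2$. Call $L$ \emph{good for $j$} if one of $L^2|b_j|$ and $L|c_j|$ is at most $\tau$ times the other. The values of $L$ that are not good for $j$ lie in an open interval whose endpoints have ratio $\tau^{-2}$. Hence one of the $K+1$ numbers
\[
L_0,\ L_0\tau^{-2},\ \dots,\ L_0\tau^{-2K}
\]
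is good for all $j=1,\dots,K$. Fix such an $L$.

Let $\beta_s$ be whichever of $-L^2\bar b_j$ and $-L\bar c_j$ has the larger modulus. Let $Y_s$ be the corresponding field, $z\partial_{\bar z}$ or $\partial_{\bar z}$. Then $|\beta_s|\ge Lg_j$. For $s\ge2$ this is at least $1/\tau$, so
\begin{equation}\label{dom}
Z_s(L)=\beta_s(Y_s+\tau W_s),
\end{equation}
where $W_s\in\mathfrak g+\mathbb C$ has coefficients bounded by $C$.

For $s=1$ we have $\ell=0$. The term $a_1\Omega_0$ may be dropped, because it annihilates $\nu_0$. The coefficients of $\partial_z$ and $\bar z\partial_z$ are at most $g_1\le\tau|\beta_1|$ in modulus. So (\ref{dom}) also holds for $s=1$ when both sides act on $\nu_0$.

The fields $z\partial_{\bar z}$ and $\partial_{\bar z}$ commute. Thus $Y_r\cdots Y_1=z^e\partial_{\bar z}^r$, where $e$ counts the factors of the first kind. Expanding the product of (\ref{dom}) and using (\ref{top}), we get
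\[
\Big|\frac{\Phi_e(L)}{\beta_1\cdots\beta_r}-(-1)^r\int\phi^{(r)}(|z|^2)\,d\nu_0\Big|\le\tau A^C .
\]
The exponent here does not depend on $\tau$ or $e$. Choose $\tau$ so that the right side is $\eta/2$. Then $L\le A^C$. Also $|\beta_1\cdots\beta_r|\ge g_1\ge\Delta^{-C}\gamma$. Therefore (\ref{upper}) gives
\[
\Big|\int\phi^{(r)}(|z|^2)\,d\nu_0\Big|\le\frac\eta2+\gamma^{-1}A^C\|\nu\|_* .
\]
By (\ref{approx}), replacing $\phi^{(r)}$ with $\chi$ costs at most $\eta/2$.
\end{proof}

\subsection{Two auxiliary lemmas}

\begin{lemma}\label{lem.proj}
For each $K$ there is $c_K\in(0,1)$ with the following properties. Given $K$ pairs of parameters $(\theta_i,\theta_i')$, some unit vector $v\perp e_1$ satisfies
\[
|\theta_i(v)-\theta_i'(v)|\ge c_K|\theta_i-\theta_i'|\qquad\text{for all }i.
\]
A uniformly random unit vector $v\perp e_1$ satisfies the same inequalities with $c_K/p$ in place of $c_K$, with probability at least $0.95$.
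\end{lemma}

\begin{proof}
Write $(m,W)=\theta_i-\theta_i'$ and $\beta=|\theta_i-\theta_i'|$. We may assume that $\beta>0$. Note that $W_{11}=0$. The entries of the projected difference are $m_1$, $v^\top m$, $e_1^\top Wv$ and $v^\top Wv$. One of them, say $q_i(v)$, satisfies $|q_i(u_i)|\ge\beta/2$ for some unit vector $u_i\perp e_1$.

Let $g$ be standard normal on a subspace $\mathcal L\subset e_1^\perp$ containing all the $u_i$. For $0<y<1/2$,
\[
\Pr\{|q_i(g)|<y\beta\}\le2\sqrt y .
\]
This is immediate if $q_i$ is constant or linear. If $q_i$ is quadratic, its restriction to $\mathcal L$ has an eigenvalue of modulus at least $\beta/2$. Condition on the coordinates orthogonal to the corresponding eigenvector. The remaining coordinate must then lie in a set of length at most $4\sqrt y$.

Take $y=(100K)^{-2}$. With probability at least $0.96$, none of these $K$ events occurs and $\|g\|^2\le50\dim\mathcal L$. In that case
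\[
|q_i(g/\|g\|)|\ge\frac{y\beta}{50\dim\mathcal L}\qquad\text{for all }i.
\]
The choices $\mathcal L=\mathrm{span}(u_1,\dots,u_K)$ and $\mathcal L=e_1^\perp$ give the two claims.
\end{proof}

\begin{lemma}\label{lem.cont}
For planar parameters $\theta,\theta'\in\Theta_\Delta$ and any $R\ge0$,
\[
\|\sigma(\theta,R)-\sigma(\theta',R)\|_*\le\Delta^C|\theta-\theta'|^{1/2}.
\]
If $|R-R'|\le1/n$ or $\min(R,R')\ge n$, then
\[
\|\sigma(\theta,R)-\sigma(\theta,R')\|_*\le\Delta^Cn^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $G$ be the Cauchy distribution function. Point masses at $x$ and $x'$ are at distance at most $\sum_i|G(x_i)-G(x_i')|$. We therefore couple the two laws through the same $U$ and treat each coordinate separately.

A coordinate has the form $m+Ra^\top U$, where $|m|\le\Delta$ and $\Delta^{-1/2}\le\|a\|\le\Delta^{1/2}$. In particular, $\Pr\{|a^\top U|\le y\}\le\Delta^{1/2}y$. The function $G$ is $1$-Lipschitz, which handles a change of $m$ and a change of $R$ by at most $1/n$. For the other cases we use
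\[
|y|G'(m+y)\le\Delta,\qquad y^2G'(m+y)\le2\Delta^2 .
\]
A change of $V$ changes $a$ by at most $\xi=\Delta^{1/2}\|V-V'\|$, and we may assume that $\xi\le1$. On the event $|a^\top U|\ge2\sqrt\xi$, the first inequality bounds the change of $G$ by $\Delta\sqrt\xi$. If $R,R'\ge n$, then on the event $|a^\top U|\ge n^{-1/2}$ the second inequality bounds it by $2\Delta^2n^{-1/2}$. The complementary events have probability at most $2\sqrt{\Delta\xi}$ and $\sqrt{\Delta/n}$, respectively.
\end{proof}

\subsection{Proofs of Theorems \ref{thm.id} and \ref{thm.stab}}

\begin{proof}[Proof of Theorem \ref{thm.id}]
We may assume that $K\ge1$ and that $\nu_0$ has total variation at most one. By Lemma \ref{lem.proj}, choose $v$ with $\theta_j(v)\ne\theta_0(v)$ for all $j\ge1$. Proposition \ref{prop} applies to the measures $B_v\nu_j$ for a large enough $\Delta$, and their sum is zero.

Letting $\eta\to0$ shows that $B_v\nu_0$ annihilates every smooth radial function supported in an annulus. Since $B_v\nu_0$ is elliptical, it is a multiple of the point mass at its center. The function of $t^\top V_0t$ in the Fourier transform of $\nu_0$ is therefore constant. So $\nu_0$ is a multiple of the point mass at $\mu_0$, and hence is zero. The same argument applies to every $\nu_j$.

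For the last assertion, subtract two representations of $P$ and group the terms with equal parameters.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.stab}]
Let $\chi_T$ be a smooth function with values in $[0,1]$ that equals $1$ on $[1/T,T]$, is supported in $[1/(2T),2T]$, and has $\|\chi_T\|_{C^2}\le CT^2$. By rescaling $\chi_T$ and $\eta$, Proposition \ref{prop} applies to $\chi_T$ with a larger exponent.

\emph{Parameters.}
Fix $j$. Let $\theta_l'$ be a parameter of $Q$ nearest to $\theta_j$, and put $\gamma_j=\min\{1,|\theta_l'-\theta_j|\}$. We claim that
\begin{equation}\label{claim}
|\theta_i'-\theta_j|\ge\frac1{3\Delta}\ \text{ for all }i\ne l\quad\Longrightarrow\quad\gamma_j\le\Delta^C\delta .
\end{equation}
Assume that $\gamma_j>0$. Apply Lemma \ref{lem.proj} to the pairs formed by $\theta_j$ and the other $2k-1$ parameters of $P$ and $Q$. In the resulting plane, take
\[
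\nu_0=w_jB_vF_j,\qquad\nu_1=-w_l'B_vF_l',
\]
and let the other $\nu_i$ be the remaining terms of $B_v(P-Q)$. Apply Proposition \ref{prop} with $\chi=\chi_\Delta$ and $\eta=1/(2\Delta)$, and with $3\Delta/c_{2k-1}$ in the role of $\Delta$. Its left side is at least $w_j\{1-t_j(\Delta)\}\ge1/\Delta$. Hence $1/(2\Delta)\le\gamma_j^{-1}\Delta^C\delta$, which proves (\ref{claim}).

If $\gamma_j\ge1/(3\Delta)$, the premise of (\ref{claim}) holds. This is impossible when $\delta$ is below a sufficiently small power of $1/\Delta$. Thus each $\theta_j$ is within $1/(3\Delta)$ of a parameter of $Q$. Because the $\theta_j$ are $1/\Delta$ apart, these $k$ parameters are distinct and exhaust those of $Q$. The premise of (\ref{claim}) therefore holds for every $j$, and (\ref{par}) follows.

A mixture with fewer components can be padded with zero-weight copies of one of them. Its parameters are then not distinct, which proves the last assertion.

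\emph{Weights.}
Assume that $k\ge2$. By Lemma \ref{lem.proj}, choose $v$ so that the $\theta_j(v)$ are at least $\Delta^{-C}$ apart. Let $\widetilde F_j$ have the radial law of $B_vF_j'$ and the parameter $\theta_j(v)$. For small $\delta$, (\ref{par}) gives $\theta_j'(v)\in\Theta_{2\Delta}$. Lemma \ref{lem.cont} then shows that the $\theta_j(v)$-elliptical measures $\nu_j=w_jB_vF_j-w_j'\widetilde F_j$ satisfy
\[
\Big\|\sum_j\nu_j\Big\|_*\le\Delta^C\delta^{1/2}.
\]
Apply Proposition \ref{prop} with $\chi_T$, isolating each $\nu_j$ in turn. This gives
\[
w_j'\ge w_j\{1-t(T)\}-\eta-(\Delta T/\eta)^C\delta^{1/2}.
\]
Take $\eta=\delta^{1/(2C+2)}$, or let $\eta\to0$ if $\delta=0$. Both sets of weights sum to one, so these lower bounds also give upper bounds. This proves (\ref{wt}).
\end{proof}

\subsection{Proofs of Theorems \ref{thm.rate} and \ref{thm.alg} and the corollaries}

The sets $\{x:x_1\le s_1,\ u^\top x\le s_2\}$, with $u,s_1,s_2$ arbitrary, form a class of VC dimension $O(p)$. For a class of VC dimension $D$, the empirical and true probabilities differ uniformly by $O(\sqrt{\{D+\log(1/\alpha)\}/n})$ with probability at least $1-\alpha$ (Devroye and Lugosi, 2001, Chapters 2--4). The adversary changes each empirical probability by at most $\varepsilon$. Hence, with probability at least $1-\alpha$,
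\begin{equation}\label{vc}
\sup_u\|B_u(\hat P-P)\|_*\le C_0\delta_n,
\end{equation}
where $C_0$ is an absolute constant.

\begin{proof}[Proof of Theorem \ref{thm.rate}]
On the event (\ref{vc}),
\[
\|\hat Q-P\|_*\le2\|\hat P-P\|_*+n^{-1/2}\le(2C_0+1)\delta_n .
\]
Now apply Theorem \ref{thm.stab}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.alg}]
We first bound the running time. In the definition of $\|\cdot\|_*$, round each $S_i$ down to a quantile whose level is a multiple of $1/n$. Distribution functions are monotone in each coordinate, so this changes the objective by $O(1/n)$. The required probabilities under $\sigma(\theta,R)$ are arc lengths, which can be computed to accuracy $1/n$ in polynomial time. Each planar fit thus consists of $(n\Delta)^C$ linear programs of polynomial size. At most $p^2$ planar fits are needed.

With probability at least $0.9$, two events hold together. The first is (\ref{vc}) with $\alpha=0.05$. The second, by Lemma \ref{lem.proj}, is that the $\theta_j(v)$ are at least $s=c'/(p\Delta)$ apart, where $c'$ depends only on $k$.

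Every $u$ in Step 2 satisfies $\|u-v\|\le2h$. If $c$ is small enough, then
\[
|\theta_j(u)-\theta_j(v)|\le6\Delta h\le s/10,\qquad\theta_j(u)\in\Theta_{4\Delta}.
\]
Hence $B_uP\in\mathcal M_2(k,Cp\Delta)$.

Round the parameters and radii of $B_uP$ to the grid, and move all radii above $n$ to $n$. By Lemma \ref{lem.cont}, the resulting mixture is within $\Delta^Cn^{-1/2}$ of $B_uP$. Together with (\ref{vc}), this shows that the planar fit is within $(p\Delta)^C\delta$ of $B_uP$. By Theorem \ref{thm.stab}, its parameters have error at most $(p\Delta)^C\delta$, and its weights satisfy the stated bound.

The assumption on $\delta$ makes this parameter error at most $s/10$. Fitted parameters at $u$ and at $v$ are then within $0.3s$ if they belong to the same component, and at least $0.7s$ apart otherwise. So Step 3 assigns the correct labels. Step 4 multiplies entrywise errors by $O(h^{-2})$. Passing from entries to norms costs a further factor of at most $p$.
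\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.k}]
On the event (\ref{vc}), the mixture $P$ itself meets the threshold, so $\hat k\le k$. If a smaller number of components met it, some mixture with fewer than $k$ components would be within $3(p/n)^{1/4}$ of $P$. The last assertion of Theorem \ref{thm.stab} excludes this.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.pca}]
By Theorem \ref{thm.rate}, every weight is estimated with error below $(1-2\pi)/2$. The weight of $F$ exceeds every other weight by at least $1-2\pi$. Hence the fitted component of largest weight is the one matched to $F$, and its shape $\hat V$ satisfies $\|\hat V-V_0\|\le\Delta^C\delta_n$. The $\sin\Theta$ theorem of Davis and Kahan (1970) gives
\[
\|\hat\Pi_m-\Pi_m\|\le\frac{2\|\hat V-V_0\|}{\lambda_m-\lambda_{m+1}},
\]
which completes the proof.
\end{proof}

\section*{References}
\begin{description}
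\item Aragam, B., Dan, C., Xing, E. P. and Ravikumar, P. (2020). Identifiability of nonparametric mixture models and Bayes optimal clustering. {\it Annals of Statistics}, 48, 2277--2302.
\item Bakshi, A., Diakonikolas, I., Jia, H., Kane, D. M., Kothari, P. K. and Vempala, S. S. (2022). Robustly learning mixtures of $k$ arbitrary Gaussians. {\it Proceedings of STOC}.
\item Belkin, M. and Sinha, K. (2010). Polynomial learning of distribution families. {\it Proceedings of FOCS}.
\item Bordes, L., Mottelet, S. and Vandekerkhove, P. (2006). Semiparametric estimation of a two-component mixture model. {\it Annals of Statistics}, 34, 1204--1232.
\item Butucea, C. and Vandekerkhove, P. (2014). Semiparametric mixtures of symmetric distributions. {\it Scandinavian Journal of Statistics}, 41, 227--239.
\item Chen, M., Gao, C. and Ren, Z. (2018). Robust covariance and scatter matrix estimation under Huber's contamination model. {\it Annals of Statistics}, 46, 1932--1960.
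\item Davis, C. and Kahan, W. M. (1970). The rotation of eigenvectors by a perturbation. III. {\it SIAM Journal on Numerical Analysis}, 7, 1--46.
\item Devroye, L. and Lugosi, G. (2001). {\it Combinatorial Methods in Density Estimation}. Springer.
\item Donoho, D. L. and Liu, R. C. (1988). The ``automatic'' robustness of minimum distance functionals. {\it Annals of Statistics}, 16, 552--586.
\item Hall, P. and Zhou, X.-H. (2003). Nonparametric estimation of component distributions in a multivariate mixture. {\it Annals of Statistics}, 31, 201--224.
\item Holzmann, H., Munk, A. and Gneiting, T. (2006). Identifiability of finite mixtures of elliptical distributions. {\it Scandinavian Journal of Statistics}, 33, 753--763.
\item Hung, H., Huang, S.-Y. and Eguchi, S. (2022). Robust self-tuning semiparametric PCA for contaminated elliptical distribution. arXiv:2206.03662.
\item Hunter, D. R., Wang, S. and Hettmansperger, T. P. (2007). Inference for mixtures of symmetric distributions. {\it Annals of Statistics}, 35, 224--251.
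\item Kalai, A. T., Moitra, A. and Valiant, G. (2010). Efficiently learning mixtures of two Gaussians. {\it Proceedings of STOC}.
\item Kalavasis, A., Kothari, P. K., Li, S. and Zampetakis, M. (2026). Learning mixture models via efficient high-dimensional sparse Fourier transforms. Preprint.
\item Moitra, A. and Valiant, G. (2010). Settling the polynomial learnability of mixtures of Gaussians. {\it Proceedings of FOCS}.
\item Novikov, G. (2025). Nearly optimal robust covariance and scatter matrix estimation beyond Gaussians. arXiv:2502.06564.
\item Pereira, J. V. and Pirio, L. (2015). {\it An Invitation to Web Geometry}. Springer.
\item Tyler, D. E. (1987). A distribution-free M-estimator of multivariate scatter. {\it Annals of Statistics}, 15, 234--251.
\item Yakowitz, S. J. and Spragins, J. D. (1968). On the identifiability of finite mixtures. {\it Annals of Mathematical Statistics}, 39, 209--214.
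\end{description}

\end{document}
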